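# Bergman–Toeplitz operators on arbitrary smooth pseudoconvex domains: a Weyl law, and failure of $L^p$ estimates in finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T_{\alpha,\beta}$ be the Bergman–Toeplitz operator with symbol $K(z,z)^{-\alpha}\delta(z)^\beta$. We find the exact asymptotics of its singular values on every smoothly bounded pseudoconvex domain in $\mathbb C^n$. In particular, for every $s>0$ it belongs to the Schatten class $S_s$ exactly when $s((n+1)\alpha+\beta)>n$. We also show that the unweighted $L^p\to L^q$ criteria of Khanh and Tien extend to all such domains when $q=2$, and fail on a domain of finite type for every $q\ne2$. The Bergman projection of that domain, which has real-analytic boundary, is bounded on $L^p$ only for $p=2$.

## 1. Introduction

Throughout, $\Omega\subset\mathbb C^n$, $n\ge2$, is a bounded pseudoconvex domain with $C^\infty$ boundary. Let $P$ be the Bergman projection, $K(z,w)$ the Bergman kernel, $K(z)=K(z,z)$, and $\delta$ the distance to $\partial\Omega$. For $\alpha,\beta\ge0$ put
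$$
\psi=K^{-\alpha}\delta^\beta,\qquad T_{\alpha,\beta}f=P(\psi f),\qquad \gamma=(n+1)\alpha+\beta .
$$
For $1<p\le q<\infty$ put $M=\psi K^{1/p-1/q}$.

### Known results

Khanh and Tien [KT], building on [CM, ARS, KLT], treat five classes of finite type domains with sharp off-diagonal kernel estimates. Their main theorem has three parts. We state the first two without the weights $\delta^a$ that they also allow.

1. $T_{\alpha,\beta}:L^p\to L^q$ is bounded if and only if $M$ is bounded.
2. Its essential norm is comparable to $\limsup_{z\to\partial\Omega}M(z)$.
3. Suppose $T_{\alpha,\beta}$ is compact on $L^2$. For $s\ge1$ it lies in $S_s$ if and only if $K^{1-s\alpha}\delta^{s\beta}\in L^1$. For $s<1$ this condition is sufficient, provided $2\alpha+\beta<2$.

Schatten criteria for general positive symbols are known in the following settings:

- strongly pseudoconvex domains [LL];
- convex domains of finite type, by Xiao, Yang and Yuan for $s\ge1$ (see [LLW, Theorem A]) and by Li, Long and Wang [LLW] for all $s>0$;
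- domains of bounded intrinsic geometry, for $s\geq1$, by Chen, Ouyang and Tang [COT].

On strongly pseudoconvex domains, Weyl laws belong to the theory of Boutet de Monvel and Guillemin [BG]; see also [E]. All these results use geometric hypotheses beyond smoothness and pseudoconvexity.

On the negative side, $P$ is unbounded on some $L^p$ spaces of certain worm domains, which have infinite type [BS]. Du [Du] recently disproved sup-norm estimates for $\bar\partial$ in finite type. I know of no earlier smoothly bounded pseudoconvex domain of finite type on which $P$ is unbounded on some $L^p$, $1<p<\infty$.

### New results

For $\zeta\in\partial\Omega$, let $0\le\mu_1\le\dots\le\mu_{n-1}$ be the eigenvalues of $(\partial^2r/\partial z_j\partial\bar z_k)$ on the complex tangent space. Here $r$ is the signed distance to $\partial\Omega$, negative in $\Omega$. Put
$$
L=\mu_1\cdots\mu_{n-1},\qquad \kappa=\frac{n!}{4\pi^n}L .
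$$
A boundary point farthest from the origin is strongly pseudoconvex, so $\kappa\not\equiv0$. Let $\sigma$ denote surface measure.

**Theorem A.** *Let $\Omega$ be any smoothly bounded pseudoconvex domain, let $\gamma>0$, and put*
$$
W=\frac1{n\cdot n!}\int_{\partial\Omega}\kappa^{\,1-n\alpha/\gamma}\,d\sigma\in(0,\infty).
$$
*The eigenvalues $\lambda_j$ of $T_{\alpha,\beta}$ on the Bergman space $A^2(\Omega)$ and its singular values $s_j$ on $L^2(\Omega)$ satisfy, as $j\to\infty$,*
$$
\lambda_j\sim\Gamma(\gamma+1)\,(W/j)^{\gamma/n},\qquad s_j\sim\Gamma(2\gamma+1)^{1/2}\,(W/j)^{\gamma/n}.
$$
*Consequently, on either space, for all $\alpha,\beta\ge0$ and all $s>0$,*
$$
T_{\alpha,\beta}\in S_s\iff s\gamma>n\iff K^{1-s\alpha}\delta^{s\beta}\in L^1(\Omega).
$$

This removes from part 3 the finite type hypothesis, the kernel hypotheses and the restriction $2\alpha+\beta<2$. It adds necessity for $s<1$ and sharpens membership to an asymptotic formula. For $\beta=0$ the exponent in $W$ is $1/(n+1)$, so the spectrum determines the total Fefferman measure of $\partial\Omega$.

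The next two theorems determine the exponents for which the unweighted parts 1 and 2 hold on all smoothly bounded pseudoconvex domains. We make no new claim about weighted spaces.

**Theorem B.** *Let $\Omega$ be any smoothly bounded pseudoconvex domain and let $1<p\le q<\infty$. If $T_{\alpha,\beta}:L^p\to L^q$ is bounded, then $M$ is bounded and $\limsup_{z\to\partial\Omega}M\lesssim\|T_{\alpha,\beta}\|_e$. Conversely, if $q=2$ and $M$ is bounded, then*
$$
\|T_{\alpha,\beta}\|\le\sup M,\qquad \|T_{\alpha,\beta}\|_e\le\limsup_{z\to\partial\Omega}M.
$$

**Theorem C.** *For $n\ge3$, the domain*
$$
\Omega_*=\Big\{|z_1|^2+|z_2|^4|z_3|^2+|z_2|^8+|z_3|^8+\sum_{j\ge4}|z_j|^2<1\Big\}
$$
*is pseudoconvex, with real-analytic boundary of D'Angelo type at most $8$. Let $1<p\le q<\infty$ with $q\neq2$, and let*
$$
\alpha=\frac1p-\frac1q,\qquad 0\le\beta<\frac18\Big|\frac12-\frac1q\Big| .
$$
*Then $M=\delta^\beta$ is bounded, but $T_{\alpha,\beta}:L^p(\Omega_*)\to L^q(\Omega_*)$ is unbounded. In particular, the Bergman projection of $\Omega_*$ is bounded on $L^p$ only for $p=2$.*

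The main new tool for Theorem A is Proposition 4. It controls the weakly pseudoconvex part of the domain by pluripotential theory, with no off-diagonal kernel estimate.

We write $|E|$ for Lebesgue measure. Implicit constants may depend on $\Omega$ and on fixed exponents. The parameter $t>0$ is always sufficiently small.

## 2. Operator preliminaries

For bounded $\varphi\ge0$, let $A_\varphi$ be the positive operator on $A^2(\Omega)$ with quadratic form $\int\varphi|f|^2$. Write $A_E=A_{1_E}$. Then $\operatorname{Tr}A_\varphi=\int\varphi K$. Since $K\gtrsim\delta^{-2}$ [OT], the symbol $\psi$ tends to $0$ at the boundary when $\gamma>0$, and $A_\psi$ is then compact.

Let $N(\lambda;A)$ count the eigenvalues of $A$ larger than $\lambda$. It is monotone in $A$, and
$$
N(\lambda+\lambda';A+A')\le N(\lambda;A)+N(\lambda';A'),\qquad N(\lambda;A)\le\lambda^{-s}\operatorname{Tr}A^s. \tag{1}
$$

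For $0<s\le1$, Rotfel'd's inequality says that $\operatorname{Tr}(\sum A_i)^s\le\sum\operatorname{Tr}A_i^s$ for positive operators. Hence, if the sets $E_i$ are disjoint and $\varphi\le\sum a_i1_{E_i}$, then
$$
\operatorname{Tr}A_\varphi^s\le\sum_i a_i^s\operatorname{Tr}A_{E_i}^{\min(s,1)}. \tag{2}
$$
This also holds for $s>1$, because Jensen's inequality gives $\operatorname{Tr}A_\varphi^s\le\int\varphi^sK$.

Finally, let $\Psi$ be an injective holomorphic map of the unit ball $\mathbb B$ into $\Omega$. If $E\subset\Psi(\varrho\mathbb B)$ with $\varrho<1$, then for every $s>0$,
$$
\operatorname{Tr}A_E^s\le C(n,\varrho,s). \tag{3}
$$
Indeed, $f\mapsto(f\circ\Psi)\det\Psi'$ is a contraction into $A^2(\mathbb B)$. On that space the Toeplitz operator with symbol $1_{\varrho\mathbb B}$ has eigenvalues $\varrho^{2|m|+2n}$, $m\in\mathbb N_0^n$.

## 3. Estimates in terms of the Levi form

Let $\nu(\zeta)$ be the inner unit normal. Points of $\Omega$ near the boundary are uniquely of the form $\zeta+y\nu(\zeta)$, with $y=\delta$.

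Fix $\zeta$. Choose unitary coordinates $(z',z_n)$ centred at $\zeta$ in which $\nu(\zeta)=(0,1)$ and the Levi form is diagonal. Put $w'=z'$ and $w_n=z_n-Q(z')$, where the holomorphic quadratic form $Q$ absorbs the pluriharmonic quadratic terms of $r$ in $z'$. This change of variables is a volume-preserving automorphism of $\mathbb C^n$. By Taylor's formula, uniformly in $\zeta$ and for $|w|\le c_0$,
$$
-r=\operatorname{Re}w_n-H(w')+O(|w_n||w|+|w|^3),\qquad H(w')=\sum_{j<n}\mu_j|w_j|^2. \tag{4}
$$
The point $\zeta+y\nu(\zeta)$ has coordinates $w=(0,y)$.

**Lemma 1.** *Let $z=\zeta+t\nu(\zeta)$.*

(a) *$t^{n+1}K(z)\lesssim\prod_{j<n}(\mu_j+t^{1/10})$.*

(b) *If $\mu_1\ge(t/2)^{1/10}$, then $t^{n+1}K(z)\gtrsim L(\zeta)$.*

(c) *$\delta^{n+1}K$ extends continuously to $\overline\Omega$, with boundary values $\kappa$.*

*Proof.* (a) Consider the polydisc
$$
|w_n-t|<\frac t2,\qquad |w_j|^2<\frac{t}{4n(\mu_j+t^{1/10})}\quad(j<n).
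$$
On it $H<t/4$, and the error in (4) is $O(t^{27/20})$. So it lies in $\Omega$, and $K(z)$ is at most the reciprocal of its volume.

(b) Write $\mu=\mu_1$. For a small fixed $c$, (4) gives $H/2<\operatorname{Re}w_n+|w_n|/2$ on $\Omega\cap\{|w|<c\mu\}$. Hence $|w_n+t|\gtrsim t+|w_n|+H$ there.

Let $\chi$ be a cutoff supported in $\{|w|<c\mu\}$, equal to $1$ on $\{|w|\le c\mu/2\}$, with $|\nabla\chi|\lesssim1/\mu$. Put
$$
f=\chi\cdot\Big(\frac{2t}{w_n+t}\Big)^{n+1}.
$$
Then $f(z)=1$, and rescaling the variables gives $\|f\|_2^2\lesssim t^{n+1}/L$.

On $\Omega\cap\operatorname{supp}\bar\partial\chi$ we have $|w_n+t|\gtrsim\mu^3$, and the distance to $z$ is $\gtrsim\mu$. This set has volume $O(\mu^{2n})$. Hörmander's estimate [Hö] with weight $2n\log|\cdot-z|$ gives a solution of $\bar\partial u=\bar\partial f$ with
$$
\int_\Omega\frac{|u|^2}{|\cdot-z|^{2n}}\lesssim t^{2n+2}\mu^{-6n-8}\lesssim t^{n+1}.
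$$
Since $u$ is holomorphic near $z$, this forces $u(z)=0$. Thus $f-u$ is holomorphic, equals $1$ at $z$, and has squared norm $\lesssim t^{n+1}/L$.

(c) At strongly pseudoconvex points this is [Hö, Theorem 3.5.1]. At the other points it follows from (a) and the continuity of $L$. ∎

When $L(\zeta)>0$, define an automorphism $u=\Phi_t(z)$ of $\mathbb C^n$ by
$$
u_j=(\mu_j/t)^{1/2}w_j\quad(j<n),\qquad u_n=w_n/t .
$$
Its real Jacobian is the constant $Lt^{-n-1}$. Put $h(u)=\operatorname{Re}u_n-|u'|^2$. The Siegel domain $\mathcal U=\{h>0\}$ is biholomorphic to the ball.

**Lemma 2.** *Let $0<s\le1$ and $b>0$. The set*
$$
E=\{\xi+y\nu(\xi):\ t\le y\le2t,\ \mu_1(\xi)\ge t^{1/10},\ L(\xi)\le b\}
$$
*satisfies $\operatorname{Tr}A_E^s\le C_s\,b\,t^{-n}$.*

*Proof.* Put $\tau=t^{4/5}$. The expression $|\xi-\zeta|^2+|\langle\xi-\zeta,\nu(\zeta)\rangle|$, with the Hermitian product, is the standard quasi-distance on $\partial\Omega$. Its balls of radius $\tau$ have area $\asymp\tau^n$ [S]. So the set of admissible $\xi$ is covered by $O(\tau^{-n})$ such balls with admissible centres.

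Fix a centre $\zeta$, and let $E_\zeta$ be the part of $E$ over its ball. In the coordinates at $\zeta$ we have $E_\zeta\subset\{|w'|\le C\sqrt\tau,\ |w_n|\le C\tau\}$. Let $\Pi$ be the same box with $2C$ in place of $C$. By (4),
$$
-r/t=h\circ\Phi_t+O(t^{1/5})\quad\text{on }\Pi. \tag{5}
$$
Thus $1/2\le h(u)\le3$ for $u\in\Phi_t(E_\zeta)$.

Let $B(u,R)$ denote Kobayashi balls of $\mathcal U$. The affine automorphism
$$
v\mapsto\Big(u'+\sqrt{h(u)}\,v',\ \ h(u)v_n+2\sqrt{h(u)}\langle v',u'\rangle+|u'|^2+i\operatorname{Im}u_n\Big)
$$
of $\mathcal U$ sends $(0,1)$ to $u$ and multiplies $h$ by $h(u)$. Hence $|B(u,1)|\asymp1$, and every $\tilde u\in B(u,3)$ satisfies
$$
h(\tilde u)\asymp1,\qquad|\tilde u'-u'|\lesssim1,\qquad|\tilde u_n-u_n|\lesssim1+|u'|.
$$
In the $w$ coordinates these two displacements are $O(t^{9/20})=o(\sqrt\tau)$ and $O(\sqrt{t\tau})=o(\tau)$. So $\Phi_t^{-1}B(u,3)$ lies in $\Pi$, and by (5) it lies in $\Omega$.

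Take a maximal disjoint family of balls $B(u,1)$ centred in $\Phi_t(E_\zeta)$. They lie in $\Phi_t(\Pi)\cap\{h\asymp1\}$, which has volume $\lesssim L(\zeta)(\tau/t)^n$. So there are $O(b(\tau/t)^n)$ of them. The corresponding balls $B(u,2)$ cover $\Phi_t(E_\zeta)$. Apply (3) to each pair $B(u,2)\subset B(u,3)$, and sum by Rotfel'd's inequality. ∎

## 4. Sublevel sets of the Bergman kernel

We use the following published facts; see [Kl] for background.

**(F1)** There is a continuous plurisubharmonic function $\rho$ on $\Omega$ with $-\rho\asymp\delta^\eta$ for some $\eta>0$ [DF]. In particular, $\Omega$ is hyperconvex.

**(F2)** On a bounded hyperconvex domain $D$, the pluricomplex Green function $G_{D,z}$ is continuous and maximal off its pole $z$, and tends to $0$ at $\partial D$. Its Monge–Ampère measure is a dimensional constant times the point mass at $z$ [De]. The set $\{G_{D,z}<-1\}$ is a hyperconvex domain with Green function $G_{D,z}+1$.

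**(F3)** $|\{G_{\Omega,z}<-a\}|\ge e^{-2na}/K(z)$ for $a\geq0$ [B3]. A version with another constant is due to Herbort [He2].

**(F4)** If $\omega$ is continuous and plurisubharmonic on $D$ with $-1\le\omega\le0$, then
$$
\int_D|G_{D,z}|^n(dd^c\omega)^n\le C_n|\omega(z)|.
$$
This is Błocki's inequality [B1] combined with (F2).

**(F5)** For compact $F\subset\Omega$, the Bedford–Taylor capacity satisfies $|F|\le C\exp(-c\operatorname{Cap}(F,\Omega)^{-1/n})$ [ACKPZ].

The use of (F4) to locate sublevel sets of Green functions goes back to Herbort and Błocki; see [B2]. Step 1 below is also taken from there.

**Lemma 3.** *Let $D\subset\Omega$ be hyperconvex, $z\in D$, and $v<0$ plurisubharmonic on $D$ with $v(z)>-\infty$. Then*
$$
|\{G_{D,z}<-1\}\cap\{v<-1\}|\le C\exp(-c|v(z)|^{-1/n}),
$$
*where $c$ and $C$ depend only on $\Omega$.*

*Proof.* Let $F$ be a finite union of closed balls in this open set, and let $\omega$ be its relative extremal function in $D$. Then $\omega$ is continuous and $\omega\ge v$. The measure $(dd^c\omega)^n$ is supported on $F$ and has mass $\operatorname{Cap}(F,D)$. By (F4),
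$$
\operatorname{Cap}(F,\Omega)\le\operatorname{Cap}(F,D)\le C_n|\omega(z)|\le C_n|v(z)|.
$$
Apply (F5) and exhaust the open set by such sets $F$. ∎

**Proposition 4.** *Let $0<s\le1$ and $0<\varepsilon<1$. For all small $t$ and all $\Lambda>0$, the set $E=\{t\le\delta\le2t,\ K\le\Lambda\}$ satisfies*
$$
\operatorname{Tr}A_E^s\le C_{s,\varepsilon}\,\Lambda\,t^{1-\varepsilon}.
$$

For $s=1$ this is trivial. The point is that it holds for arbitrarily small $s$.

*Proof.* We may assume $E\ne\emptyset$. Put $\ell=\log(1/t)$. For $z\in E$ write
$$
G_z=G_{\Omega,z},\qquad D_z=\{G_z<-1\},\qquad U_z=\{G_z<-2\}=\{G_{D_z,z}<-1\}.
$$
By (F3) and Lemma 1(a),
$$
|U_z|\gtrsim1/\Lambda\qquad\text{and}\qquad|U_z|\gtrsim t^{n+1}. \tag{6}
$$

*Step 1: $D_z\subset\{\delta>t^2\}$.* On the sphere of radius $t/2$ about $z$ we have $G_z\ge\log(t/(2\operatorname{diam}\Omega))\ge-C\ell$ and $-\rho\gtrsim t^\eta$. By maximality, $G_z\ge C'\ell t^{-\eta}\rho$ outside this sphere. So $\delta\gtrsim t\ell^{-1/\eta}$ on $D_z$, which proves the claim.

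By the mean value inequality, every $f\in A^2(\Omega)$ with $\|f\|_2=1$ therefore satisfies
$$
|f|<t^{-3n}\quad\text{on }D_z,\ \text{for all }z\in E. \tag{7}
$$

*Step 2: most of $U_z$ lies in $\Sigma=\{\delta<t^{1-\varepsilon/2}\}$.* Take $v=C\rho\,t^{-(1-\varepsilon/2)\eta}$, with $C$ so large that $v<-1$ off $\Sigma$. Then $|v(z)|\lesssim t^{\varepsilon\eta/2}$. Lemma 3 on $D_z$ and (6) give, for small $t$,
$$
|U_z\setminus\Sigma|\le C\exp(-ct^{-\varepsilon\eta/(2n)})\le\tfrac13|U_z|.
$$

*Step 3: a greedy selection.* Choose $z_1,z_2,\ldots\in E$ successively, for as long as possible, subject to
$$
\Big|(U_{z_j}\cap\Sigma)\setminus\bigcup_{i<j}U_{z_i}\Big|\ge\tfrac13|U_{z_j}|.
$$
The sets on the left are disjoint subsets of $\Sigma$. By (6), the process stops after
$$
J\lesssim\Lambda|\Sigma|\lesssim\Lambda t^{1-\varepsilon/2}
$$
steps. Put $O=\bigcup_{j\le J}U_{z_j}$. Since no further point can be chosen, Step 2 gives
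$$
|U_z\cap O|\ge\tfrac13|U_z|\gtrsim t^{n+1}\qquad\text{for every }z\in E. \tag{8}
$$

*Step 4: vanishing at the $z_j$ forces smallness on $E$.* Let $\|f\|_2=1$, and suppose that $f$ vanishes to order at least $m\ge1$ at every $z_j$. Put
$$
v=m^{-1}\log(t^{3n}|f|).
$$
By (7), $v<0$ on every $D_z$. By the definition of the Green function, $v\le G_{z_j}+1$ on $D_{z_j}$. Hence $v<-1$ on $O$.

Let $z\in E$ with $f(z)\ne0$. Lemma 3 on $D_z$ and (8) give $t^{n+1}\lesssim\exp(-c|v(z)|^{-1/n})$. So $v(z)\le-c'\ell^{-n}$, and therefore
$$
\sup_E|f|\le t^{-3n}\exp(-c'm\ell^{-n}).
$$

The vanishing conditions define a subspace of codimension at most $Jm^n$. By the min–max principle, for a large constant $C$,
$$
\lambda_{Jm^n+1}(A_E)\le\exp(-c'm\ell^{-n})\qquad\text{whenever }m\ge m_0:=\lceil C\ell^{n+1}\rceil.
$$
Since $\|A_E\|\le1$, it follows that
$$
\operatorname{Tr}A_E^s\lesssim Jm_0^n+J\sum_{m\ge m_0}m^{n-1}e^{-c'sm\ell^{-n}}\lesssim J\ell^{n(n+1)}\lesssim\Lambda t^{1-\varepsilon}.\qquad∎
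$$

## 5. The scaling limit

Let $\gamma>0$ and fix $R>1$. Put
$$
Z=Z(t,R)=\{\zeta+y\nu(\zeta):\ L(\zeta)>1/R,\ t/R<y<Rt\},\qquad\varphi_t=t^{-\gamma}\psi1_Z .
$$
By Lemma 1(c), the functions $\varphi_t$ are uniformly bounded.

Define $F_R(\zeta,y)=\kappa(\zeta)^{-\alpha}y^\gamma$ if $L(\zeta)>1/R$ and $1/R<y<R$, and $F_R=0$ otherwise. On $\partial\Omega\times(0,\infty)$ put
$$
\widehat F_R(\zeta,x)=x\int_0^\infty F_R(\zeta,y)e^{-xy}\,dy,\qquad d\mathfrak m=\frac{\kappa(\zeta)}{n!}\,x^{n-1}\,dx\,d\sigma(\zeta).
$$

**Lemma 5.** *For every $\theta>0$, $\ \lim_{t\to0}t^nN(\theta;A_{\varphi_t})=\mathfrak m\{\widehat F_R>\theta\}$.*

*Proof.* We combine the scaling method with the moment method for Szegő limit theorems. In the first two steps, fix $\zeta$ with $L(\zeta)>1/R$.

*Step 1: convergence of the projections.* Let $\Omega_t=\Phi_t(\Omega)$, with Bergman kernel $K_t$ and projection $P_t$. Extend all functions by zero, so that all operators act on $L^2(\mathbb C^n)$.

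By (4), $-t^{-1}r\circ\Phi_t^{-1}\to h$ locally uniformly. So compact subsets of $\mathcal U$ eventually lie in $\Omega_t$, and compact subsets of $\{h<0\}$ eventually miss it. Consequently, a weak limit of functions in $A^2(\Omega_t)$, as $t\to0$, belongs to $A^2(\mathcal U)$. The convergence is also pointwise on $\mathcal U$.

For $u\in\mathcal U$, Lemma 1(c) gives
$$
K_t(u,u)=\frac{t^{n+1}}{L(\zeta)}K(\Phi_t^{-1}u)\longrightarrow\frac{n!}{4\pi^n}h(u)^{-n-1}=K_{\mathcal U}(u,u).
$$
Any weak limit point $g$ of $K_t(\cdot,u)$ thus satisfies $\langle g,K_{\mathcal U}(\cdot,u)\rangle=g(u)=K_{\mathcal U}(u,u)$. Expanding the squared norm of the difference shows that $K_t(\cdot,u)\to K_{\mathcal U}(\cdot,u)$ in $L^2$.

These kernels span a dense subspace of $A^2(\mathcal U)$, so $P_tf\to f$ for $f\in A^2(\mathcal U)$. If $f\perp A^2(\mathcal U)$, then $\|P_tf\|^2=\langle P_tf,f\rangle\to0$ by the statement about weak limits. Hence $P_t\to P_{\mathcal U}$ strongly.

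Also, $\varphi_t\circ\Phi_t^{-1}\to F_R(\zeta,h)$ boundedly and almost everywhere. So the corresponding multiplication operators converge strongly.

*Step 2: the model operator.* The functions in $A^2(\mathcal U)$ that depend only on $u_n$ are those invariant under the rotations $u'\mapsto e^{i\vartheta}u'$. They therefore form a reducing subspace for every Toeplitz operator with bounded symbol $F(h)$.

By the Paley–Wiener theorem, they are the functions $f=\int_0^\infty g(x)e^{-xu_n/2}dx$ with $g\in L^2(x^{-n}dx)$. Plancherel's theorem in $\operatorname{Im}u_n$ and a Gaussian integral in $u'$ give
$$
\int_{\mathcal U}F(h)|f|^2=c_n\int_0^\infty\Big(x\int_0^\infty F(y)e^{-xy}dy\Big)|g(x)|^2x^{-n}\,dx.
$$
So the Toeplitz operator with symbol $F_R(\zeta,h)$ multiplies $g$ by $\widehat F_R(\zeta,\cdot)$. The Bergman kernel with pole $(0,y)$ is a multiple of $(u_n+y)^{-n-1}$. It corresponds to a multiple of $g=x^ne^{-xy/2}$.

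Let $k_z=K(\cdot,z)/K(z)^{1/2}$ with $z=\zeta+ty\nu(\zeta)$. By Step 1, for each integer $d\ge1$,
$$
\langle A_{\varphi_t}^{d-1}k_z,k_z\rangle\longrightarrow\frac{y^{n+1}}{n!}\int_0^\infty\widehat F_R(\zeta,x)^{d-1}x^ne^{-xy}\,dx. \tag{9}
$$

*Step 3: moments.* We have
$$
\operatorname{Tr}A_{\varphi_t}^d=\int_\Omega\varphi_t(z)K(z)\langle A_{\varphi_t}^{d-1}k_z,k_z\rangle\,dV(z).
$$
On $Z$, in the variables $(\zeta,y)$ of Step 2, $dV=(1+O(t))\,t\,dy\,d\sigma$ and $t^{n+1}K(z)\to\kappa(\zeta)y^{-n-1}$ boundedly. Dominated convergence, (9) and Fubini's theorem yield
$$
t^n\operatorname{Tr}A_{\varphi_t}^d\longrightarrow\int\widehat F_R^{\,d}\,d\mathfrak m<\infty.
$$

Consider the measures that put mass $t^n\lambda$ at each eigenvalue $\lambda$ of $A_{\varphi_t}$. They are supported in a fixed bounded interval, and all their moments converge. So they converge weakly to the image of $\widehat F_R\,d\mathfrak m$ under $\widehat F_R$.

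This limit has no atom at $\theta$, because $\widehat F_R(\zeta,\cdot)$ is real-analytic and tends to $0$ at infinity. Integrating $\lambda^{-1}1_{\{\lambda>\theta\}}$ proves the lemma. ∎

## 6. Proof of Theorem A

Let $\gamma>0$ and $s_0=n/\gamma$. We repeatedly use the inequality
$$
1-s_0\alpha\ge\frac1{n+1}>0. \tag{10}
$$

Fix a large $k_0$. For $k\ge k_0$, split the shell $\{2^{-k}\le\delta<2^{1-k}\}$ into two parts. Let $Y_k$ be the part lying over boundary points with $\mu_1\ge2^{-k/10}$, and let $X_k$ be the rest. Put $Y=\bigcup Y_k$ and $X=\Omega\setminus Y$.

**Step 1: the degenerate part.** Let $X_{k,m}$ be the subset of $X_k$ on which
$$
2^{-m-1}<2^{-k(n+1)}K\le2^{-m}.
$$
By Lemma 1(a), it is empty unless $m\ge k/10-C$. On it, $\psi\lesssim2^{m\alpha-k\gamma}$. Proposition 4 gives
$$
\operatorname{Tr}A_{X_{k,m}}^{\min(s,1)}\lesssim2^{k(n+\varepsilon)-m}.
$$
By (3), any fixed compact part of $\Omega$ contributes a finite amount to (2). So for $0<s\le s_0$,
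$$
\operatorname{Tr}A_{\psi1_X}^s\lesssim1+\sum_k2^{k(n+\varepsilon-s\gamma)}\sum_{m\ge k/10-C}2^{-m(1-s\alpha)}\lesssim1+\sum_k2^{k(n+\varepsilon-s\gamma-(1-s\alpha)/10)}.
$$
By (10), the last series converges for some $\varepsilon>0$ and some $s<s_0$. By (1), for every $\theta>0$,
$$
t^nN(\theta t^\gamma;A_{\psi1_X})\to0. \tag{11}
$$

**Step 2: the tails.** We claim that for every $\theta>0$,
$$
\lim_{R\to\infty}\limsup_{t\to0}\ t^nN(\theta t^\gamma;A_{\psi1_{Y\setminus Z(t,R)}})=0. \tag{12}
$$
Let $Y_{k,m}$ be the part of $Y_k$ over boundary points with $2^{-m-1}<L\le2^{-m}$. Here $m$ is bounded below. Fix $0<s<\min(s_0,1)$. By Lemmas 1(b) and 2,
$$
\psi\le C2^{m\alpha-k\gamma}\ \text{ on }Y_{k,m},\qquad\operatorname{Tr}A_{Y_{k,m}}^s\lesssim2^{kn-m}.
$$

Put $x_k=2^{-k}/t$. The pieces with $C2^{m\alpha}x_k^\gamma\le\theta/2$ together give an operator of norm at most $\theta t^\gamma/2$. So (1) and (2) bound the quantity $t^nN$ in (12) by
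$$
C_\theta\sum2^{-m(1-s\alpha)}x_k^{s\gamma-n}.
$$
The sum runs over pairs $(k,m)$ with $x_k\ge c_\theta2^{-m\alpha/\gamma}$ and $Y_{k,m}\not\subset Z$.

Since $s\gamma<n$, the sum over $k$ for fixed $m$ is $O_\theta(2^{-m(1-s_0\alpha)})$. By (10), the terms with $m>m_1$ therefore contribute $O_\theta(2^{-m_1/(n+1)})$ for any $m_1\geq0$.

Now fix $m_1$ and take $R$ large in terms of $m_1$ and $\theta$. Every term with $m\le m_1$ has $2^{-m-1}>1/R$ and $x_k>1/R$. So $Y_{k,m}\not\subset Z$ forces $x_k>R/2$, and these terms contribute $O_\theta(R^{s\gamma-n})$. Letting $R\to\infty$ and then $m_1\to\infty$ proves (12).

**Step 3: the asymptotics.** As $R\to\infty$, the function $\widehat F_R$ increases to $\Gamma(\gamma+1)\kappa^{-\alpha}x^{-\gamma}$ on $\{\kappa>0\}$. Hence
$$
\mathfrak m\{\widehat F_R>\theta\}\ \uparrow\ \theta^{-n/\gamma}W',\qquad W'=\Gamma(\gamma+1)^{n/\gamma}W.
$$
Since $A_\psi\ge A_{\psi1_Z}$, Lemma 5 gives $\liminf t^nN(t^\gamma;A_\psi)\ge W'$.

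In the other direction, for $0<\theta<1/2$, (1) gives
$$
N(t^\gamma;A_\psi)\le N(1-2\theta;A_{\varphi_t})+N(\theta t^\gamma;A_{\psi1_X})+N(\theta t^\gamma;A_{\psi1_{Y\setminus Z}}).
$$
Multiply by $t^n$ and let $t\to0$, then $R\to\infty$, then $\theta\to0$. Lemma 5, (11) and (12) give $\limsup t^nN(t^\gamma;A_\psi)\le W'$.

Thus $N(\lambda;A_\psi)\sim W'\lambda^{-n/\gamma}$, which is the stated formula for $\lambda_j$.

On $L^2(\Omega)$, the operator $T_{\alpha,\beta}T_{\alpha,\beta}^*=P\psi^2P$ has the same nonzero eigenvalues as $A_{\psi^2}$. Replacing $(\alpha,\beta)$ by $(2\alpha,2\beta)$ doubles $\gamma$ and leaves $W$ unchanged. This gives the formula for $s_j$.

**Step 4: Schatten classes.** The asymptotics show that $T_{\alpha,\beta}\in S_s$ exactly when $s\gamma>n$. This remains true for $\gamma=0$, since $T_{0,0}=P$ is not compact.

If $s\alpha\ge1$, then $s\gamma>n$ and $K^{1-s\alpha}\delta^{s\beta}$ is bounded. If $s\alpha<1$, write
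$$
K^{1-s\alpha}\delta^{s\beta}=(\delta^{n+1}K)^{1-s\alpha}\,\delta^{s\gamma-n-1}.
$$
By Lemma 1(c), the first factor is bounded, and it is bounded below near a strongly pseudoconvex point. So the product is integrable exactly when $s\gamma>n$. ∎

## 7. Proof of Theorem B

**Upper bounds.** Let $q=2$, and let $p'\ge2$ be conjugate to $p$. For $g\in A^2(\Omega)$ we have $|g|^2\le K\|g\|_2^2$. So for every Borel set $E$,
$$
\int_E\psi^{p'}|g|^{p'}\le\sup_E\big(\psi^{p'}K^{p'/2-1}\big)\|g\|_2^{p'}=\big(\sup_EM\big)^{p'}\|g\|_2^{p'}.
$$
By duality, $f\mapsto P(\psi1_Ef)$ has norm at most $\sup_EM$ from $L^p$ to $L^2$. For compact $E\subset\Omega$ this operator is compact, by Montel's theorem applied to its adjoint. Both upper bounds follow.

**Lower bound.** Put $\vartheta=1/p-1/q$. If $\alpha>\vartheta$, then $M\to0$ at the boundary and there is nothing to prove. Otherwise write
$$
M=(\delta^{n+1}K)^{\vartheta-\alpha}\delta^{\gamma-(n+1)\vartheta}.
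$$
Choose $\zeta$ maximizing $\kappa$, and put $z_t=\zeta+t\nu(\zeta)$. By Lemma 1(c), $M(z_t)\to\limsup_{z\to\partial\Omega}M$ in $[0,\infty]$.

Let $B_t$ be the preimage under $\Phi_t$ of the Euclidean ball of radius $1/4$ about $(0,1)$. By (4) and Lemma 1(c), we have $B_t\subset\Omega$, $|B_t|K(z_t)\asymp1$, and $\psi\asymp\psi(z_t)$ on $B_t$. Since $\Phi_t$ has constant Jacobian, the mean value property gives
$$
P1_{B_t}=|B_t|K(\cdot,z_t),\qquad\|K(\cdot,z_t)\|_q\ge|B_t|^{1/q}K(z_t).
$$
So $f_t=1_{B_t}/\psi$ satisfies
$$
\frac{\|T_{\alpha,\beta}f_t\|_q}{\|f_t\|_p}\gtrsim\psi(z_t)|B_t|^{-\vartheta}\asymp M(z_t).
$$
As $|B_t|\to0$, the functions $f_t/\|f_t\|_p$ tend weakly to $0$ in $L^p$. Hence $\limsup M\lesssim\|T_{\alpha,\beta}\|_e$. In particular, the continuous function $M$ is bounded. ∎

## 8. Proof of Theorem C

The domain is a relative of Herbort's example of logarithmic growth of the Bergman kernel [He1]. Testing a projection on Fourier modes is a standard device; see for example [Z]. The key point here is that $z_2$ has comparable $L^2$ mass on two boxes of very different volumes.

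**Geometry.** We have $\Omega_*=\{|F|^2<1\}$ with
$$
F=(z_1,\ z_2^2z_3,\ z_2^4,\ z_3^4,\ z_4,\dots,z_n).
$$
The function $|F|^2$ is plurisubharmonic and has positive radial derivative on the boundary. So $\Omega_*$ is a bounded pseudoconvex complete Reinhardt domain with real-analytic boundary.

Let $\phi(\tau)$ be a holomorphic curve of multiplicity $m$ through a boundary point. Then $F\circ\phi-F(\phi(0))$ vanishes to some order $m'\le4m$. The coefficient of $\tau^{m'}\bar\tau^{m'}$ in $|F\circ\phi|^2$ is nonzero. So the type is at most $8$, by the same argument as in [Du].

**Norms of monomials.** Let $e_k=z_1^kz_2$ and $S=|F|^2-|z_1|^2$. Integrating in $z_1$ gives
$$
\|e_k\|_2^2=\frac{\pi}{k+1}\int_{S<1}|z_2|^2(1-S)^{k+1}\le\frac\pi k\int_{S<1}|z_2|^2e^{-kS}.
$$
Integrate in $z_4,\dots,z_n$, and substitute $v=|z_2|^4$ and $y=|z_3|^2$. For $k\ge2$ we get
$$
\|e_k\|_2^2\lesssim k^{2-n}\int_0^1\!\!\int_0^\infty e^{-k(vy+v^2)}dv\,dy\lesssim k^{2-n}\int_0^1\min\Big(\frac1{ky},\frac1{\sqrt k}\Big)dy\lesssim k^{1-n}\log k. \tag{13}
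$$

**Two boxes.** Let $k$ be large and put $a=1-3/k$. Define radii
$$
(r_{1,2},r_{1,3})=(k^{-1/8},k^{-1/4}),\qquad(r_{2,2},r_{2,3})=(k^{-3/16},k^{-1/8}),
$$
and $r_{i,l}=k^{-1/2}$ for $l\ge4$. For $i=1,2$ and a small fixed $c>0$, put
$$
B_i=\{|z_1-a|<1/k,\quad cr_{i,l}<|z_l|<2cr_{i,l}\ \ (l\ge2)\},\qquad V_i=|B_i|.
$$
Then
$$
V_1\asymp k^{1-n-3/4},\qquad V_2\asymp k^{1-n-5/8},\qquad r_{i,2}^2V_i\asymp k^{-n}. \tag{14}
$$

At either set of radii, each monomial of $S$ is at most $1/k$. So for small $c$, the polydisc with polyradius $(1/k,cr_{i,2},\dots,cr_{i,n})$ about any point of $B_i$ lies in $\Omega_*$. It follows that on $B_i$,
$$
K\lesssim V_i^{-1},\qquad\delta\gtrsim1/k,\qquad\psi\gtrsim V_i^\alpha k^{-\beta}.
$$
Since $\alpha=1/p-1/q$, the bounded, compactly supported function $f_i=z_21_{B_i}/\psi$ satisfies
$$
\|f_i\|_p\lesssim k^\beta r_{i,2}V_i^{1/q}. \tag{15}
$$

**The image of $f_i$.** The monomials form an orthogonal basis of $A^2(\Omega_*)$. By rotation invariance in $z_2,\dots,z_n$, the function $z_21_{B_i}$ is orthogonal to every monomial other than the $e_m$. The mean value property in $z_1$ gives $\langle z_21_{B_i},e_m\rangle=a^m\int_{B_i}|z_2|^2$. Therefore
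$$
T_{\alpha,\beta}f_i=z_2\,g_i(z_1),\qquad g_i(z_1)=\Big(\int_{B_i}|z_2|^2\Big)\sum_{m\ge0}\frac{a^mz_1^m}{\|e_m\|_2^2}.
$$

At $z_1=a$ all terms are positive. Keep those with $k\le m\le2k$, for which $a^{2m}\gtrsim1$. By (13) and (14),
$$
g_i(a)\gtrsim k^{-n}\cdot k\cdot\frac{k^{n-1}}{\log k}=\frac1{\log k}.
$$
Now integrate over the *other* box $B_j$, $j\ne i$, and use the subharmonicity of $|g_i|^q$. This gives
$$
\|T_{\alpha,\beta}f_i\|_q\gtrsim\frac{r_{j,2}V_j^{1/q}}{\log k}.
$$
Together with (14) and (15), we obtain
$$
\frac{\|T_{\alpha,\beta}f_i\|_q}{\|f_i\|_p}\gtrsim\frac{k^{-\beta}}{\log k}\Big(\frac{V_i}{V_j}\Big)^{1/2-1/q}.
$$

Take $(i,j)=(2,1)$ if $q>2$, and $(i,j)=(1,2)$ if $q<2$. Since $V_2/V_1\asymp k^{1/8}$, the right side is comparable to
$$
\frac{k^{\frac18\left|\frac12-\frac1q\right|-\beta}}{\log k},
$$
which tends to infinity. The case $p=q$, $\alpha=\beta=0$ is the statement about the Bergman projection. ∎
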